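\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,enumerate}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{mainthm}[equation]{Main Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
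\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bG}{\mathbf G}
\newcommand{\Ver}{\mathsf V}

\begin{document}

\title{Complex multiplication and Galois images in unramified abelian covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pieces into which the deck group cuts the cohomology of the unramified cyclic covers of a fixed variety. For every curve of genus at least $2$, we prove that only finitely many of the resulting Prym varieties have a factor with complex multiplication. We prove an analogous statement in any dimension when the Albanese variety is simple of dimension at least $2$. For a curve with simple Jacobian, we show that all but finitely many pieces have the largest possible Galois image, and we deduce the Hodge, Tate, and Mumford--Tate conjectures for all powers of these Prym varieties.
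\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

When a finite abelian group acts on a variety, its characters split the cohomology, and the $L$-series factors accordingly. The pieces can be very degenerate. Weil \cite{Weil} showed that every piece of a Fermat curve is given by a Hecke character, and Aoki--Shioda \cite{AS} described the pieces of Fermat surfaces that consist of algebraic classes. Doran--Kelly--Salerno--Sperber--Voight--Whitcher \cite{DKSSVW} wrote the $L$-series of five symmetric K3 pencils as products of hypergeometric $L$-series. In each pencil, 18 of the 21 dimensions of primitive cohomology are algebraic.

Any such decomposition raises two questions. Which pieces degenerate to Hecke or Artin $L$-series? And do the other pieces break up further, for reasons that the symmetry does not explain?

\subsection{Our context}

In the examples above the group acts with fixed points. The Hodge numbers of a piece then vary with the character, which gives combinatorial tests such as the interlacing criterion \cite{BH}. A pencil also has a Picard--Fuchs equation, whose monodromy governs the very general member.

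We take up both questions for the unramified abelian covers of a single variety over a number field. Neither tool is available here: the Hodge numbers of a general piece do not depend on the character, and there is no parameter to vary. We find that the behavior is opposite to that of the Fermat tower.

\subsection{Notation}

Let $X$ be a smooth, projective, geometrically connected variety over a number field $K\subset\C$, and let $P=\Pic^0(X)$. Subvarieties, endomorphisms, and simplicity of abelian varieties are always understood geometrically.

A nonzero torsion point $y\in P(\overline K)$ of order $m$ gives a line bundle $L_y$ and a connected \'etale cyclic cover $X_y\to X$ of degree $m$. Let
\[ H^i_y\subseteq H^i(X_y,\Q) \]
be the part on which the deck group acts through faithful characters. It is a vector space over $\Q(\zeta_m)$ and depends only on $\langle y\rangle$. We say that $H^i_y$ has \emph{complex multiplication} (CM) if, for every prime $\ell$, an open subgroup of the Galois group acts on $H^i_y\otimes\Q_\ell$ through a torus.

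Now let $X$ be a curve of genus $g\geq2$, and write $J=P$. Then $H^1_y$ has dimension $n=2g-2$ over $\Q(\zeta_m)$. It is the first cohomology of the \emph{Prym variety} $A_y$, of dimension $(g-1)\varphi(m)$. For a prime $\lambda$ of $\Q(\zeta_m)$, let $\bG_\lambda\subseteq\GL_n$ be the identity component of the Zariski closure of the Galois image on the $\lambda$-adic completion of $H^1_y$.

If $X$ is hyperelliptic, its involution lifts to an involution $\iota$ of $X_y$ that inverts the deck group. The form $\langle x,\iota^*x'\rangle$ is then the trace of an alternating $\Q(\zeta_m)$-bilinear form, so $\bG_\lambda\subseteq\GSp_n$. We call $y$ \emph{full} if, for all $\lambda$,
\[ \bG_\lambda=\begin{cases}\GL_n,&\text{if $X$ is not hyperelliptic;}\\ \GSp_n,&\text{if $X$ is hyperelliptic.}\end{cases} \]

\subsection{Results}

Our first theorem concerns degenerate pieces.

\begin{mainthm}\label{thm:CM}
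The following statements hold.
\begin{enumerate}[(a)]
\item Let $X$ be any curve of genus at least $2$. There are only finitely many $y$ such that $A_y$ has a nonzero abelian subvariety with complex multiplication.
\item Let $X$ have any dimension, and suppose that $P$ is simple of dimension at least $2$. For each $i$, there are only finitely many $y$ such that $H^0(X,\Omega^i\otimes L_y)\neq0$ and $H^i_y$ has complex multiplication.
\end{enumerate}
\end{mainthm}

The condition on holomorphic forms in (b) is needed. If $X$ is an abelian surface blown up at a point, then every $H^2_y$ consists of algebraic classes.

Our second theorem shows that, for curves, the pieces rarely break up at all.

\begin{mainthm}\label{thm:full}
Let $X$ be a curve of genus $g\geq2$. There is a constant $c$ for which the following statements hold.
\begin{enumerate}[(a)]
\item If $J$ is simple, or if $g=2$, then all but finitely many $y$ are full.
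\item For every prime $p>c$, the non-full $y$ of order prime to $p$ lie in finitely many torsion translates of proper abelian subvarieties of $J$.
\item For every non-full $y$, of any order $m$, there are a proper abelian subvariety $B\subset J$ and an integer $a\geq1$ with $ay\in B$ and $a\deg B\leq(c\log m)^c$.
\end{enumerate}
\end{mainthm}

In section \ref{sec:app} we deduce that the CM part of the Jacobian has bounded dimension over all unramified abelian covers of a given curve. For full $y$, we deduce that the Euler factors of $H^1_y$ admit no further systematic factorization, and that all powers of $A_y$ satisfy the Hodge, Tate, and Mumford--Tate conjectures.

\begin{rmk}
For a nonsimple Jacobian with $g\geq3$, one expects Main Theorem \ref{thm:full}(b) to hold with no condition on the order. We obtain only the approximation (c). We also do not determine the endomorphisms of $A_y$ that fail to commute with the deck group.
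\end{rmk}

\subsection{Contribution and relation to previous work}

When the curve moves in moduli, the monodromy of its Prym varieties is large, by work of Looijenga \cite{Lo}, Landesman--Litt--Sawin \cite{LLS}, and Rains \cite{Rains}. These results describe a very general curve. They do not control the infinitely many covers of a given curve over $\overline\Q$.

For a fixed variety, Kr\"amer--Weissauer \cite{KW} attach a Tannakian group to the family of all character twists, and Forey--Fres\'an--Kowalski \cite{FFK} prove equidistribution of Frobenius as the character varies. Such statistical information can bound the proportion of exceptional characters, but it does not exclude a sparse infinite set. Our contribution is finiteness.

Several ideas come from elsewhere. Dwork--Ogus \cite{DO} used Frobenius modulo $p^2$ to obstruct canonical lifts of Jacobians, and Raynaud worked modulo $p^2$ in his study of the Manin--Mumford conjecture \cite{Ra2}. Our alternation between Frobenius and passage to the associated graded resembles the Higgs--de Rham flow of Lan--Sheng--Zuo \cite{LSZ}. The method of restricting Picard bundles to curves is that of Ein--Lazarsfeld \cite{EL}. Proposition \ref{prop:lift} is a quantitative form of a consequence of Chambert-Loir's equidistribution theorem \cite{CL}, proved with an interpolation determinant in the manner of Laurent.

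\subsection{Proof strategy and plan of paper}

Both theorems come from comparing two rates of growth. Modulo $p$, Frobenius carries the cohomology of $L_y$ to that of $L_{py}$. As $y$ varies, these cohomology groups form vector bundles on $P$. Frobenius multiplies their degrees by $p$, whereas $y\mapsto py$ multiplies them by $p^2$. So a structure preserved by both Frobenius and the Hodge filtration can seldom persist along a subvariety of $P$. All our bounds are polynomial in $p$, which lets us take $p\nmid m$ of size about $\log m$.

First, in section \ref{sec:frob}, we put Frobenius in a family over $P$. Second, in section \ref{sec:CM}, we treat complex multiplication. Third, in section \ref{sec:full}, we treat Galois images for curves. Finally, in section \ref{sec:proof}, we prove the main theorems and give the applications.

\section{Frobenius on twisted cohomology}\label{sec:frob}

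In this section, we show that the divided Frobenius modulo $p$ for all covers $X_y$ comes from a single algebraic family over $P$. Throughout, either $X$ is a curve of genus at least $2$ and $i=1$, or $P$ is simple of dimension at least $2$ and $i$ is fixed.

\subsection{Setup}

Enlarging $K$, choose a base point of $X$, taking a Weierstrass point if $X$ is a hyperelliptic curve. Let $\cP$ be the normalized Poincar\'e bundle on $X\times P$, and let $\pi$ be the projection to $P$. Fix a symmetric ample line bundle $\Theta$ on $P$, with class $\theta$, and embed $P$ by $\Theta^3$. For a curve, we take $\theta$ to be the principal polarization. Put
\[ \cK^a=R\pi_*(\Omega^a_X\otimes\cP)[-a]. \]

The loci where the numbers $h^b(\Omega^a\otimes L_y)$ jump are finite unions of torsion translates of abelian subvarieties \cite{GL,Si}. So these numbers are constant outside a finite subgroup $\Sigma\subset P$. For a curve, we take $\Sigma=\{0\}$. Spread everything out over $\Z_K[1/N]$ so that the cohomology sheaves of the $\cK^a$ are locally free off $\Sigma$. On $P\smallsetminus\Sigma$ we obtain vector bundles
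\[ \cG^a=\cH^i(\cK^a),\qquad \cG^a(y)=H^{i-a}(X,\Omega^a\otimes L_y),\qquad \cG=\textstyle\bigoplus_a\cG^a. \]

From now on, $p$ is a prime that is sufficiently large in terms of $X$. Let $k=\overline\F_p$ and $W=W(k)$. Fix an embedding $v$ of $\overline K$ in an algebraic closure of $W[1/p]$, and use the same letters for objects and their reductions to $k$. Reduction is injective on torsion points of order prime to $p$. The letter $c$ denotes constants independent of $p$, $v$, and $y$, which may change from line to line.

\subsection{The Deligne--Illusie decomposition in a family}

A prime symbol denotes base change by the Frobenius of $k$. Let $F_X\colon X\to X'$ be the relative Frobenius and let $\Ver=F_X^*\colon P'\to P$, so that $\Ver(y')=py$. The lift of $X$ to $W$ determines an isomorphism
\[ \textstyle\bigoplus_a\Omega^a_{X'}[-a]\xrightarrow{\sim}F_{X*}\Omega_X^\bullet \]
in the derived category of $\cO_{X'}$-modules, compatible with \'etale pullback \cite[\S2]{DI}. Tensor with $\cP'$ and push forward to $P'$ to get
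\begin{equation}\label{eq:DI}
\Phi\colon\textstyle\bigoplus_a(\cK^a)'\xrightarrow{\sim}\cD.
\end{equation}
Here $\cD$ computes the de Rham cohomology of $L_y^p$ with its canonical connection. It has a Hodge filtration by complexes $\cD^a$, with graded pieces $\Ver^*\cK^a$.

Except in section \ref{sec:generic}, we pull this back along the relative Frobenius $P\to P'$. With $\Fr$ the absolute Frobenius, it then reads
\begin{equation}\label{eq:DI2}
\textstyle\bigoplus_a\Fr^*\cK^a\simeq\cD,\qquad \gr^a\cD=[p]^*\cK^a.
\end{equation}
Off $[p]^{-1}\Sigma$, a dimension count shows that the Hodge spectral sequence of $\cD$ degenerates. So when $py\notin\Sigma$, the map $\Phi$ is a semilinear bijection from $\cG(y)$ to the filtered space $H^i_{\mathrm{dR}}(X,L_y^p)$, whose associated graded is $\cG(py)$.

\begin{defn}
For subspaces $N\subseteq\cG^a(y)$ and $N^+\subseteq\cG^b(py)$, write $N\rightsquigarrow N^+$ if $\Phi(N)$ lies in $\Fil^b$ and maps isomorphically onto $N^+$.
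\end{defn}

Every line $\ell_0\subseteq\cG^{w_0}(y)$ has a unique \emph{trajectory} $\ell_0\rightsquigarrow\ell_1\rightsquigarrow\cdots$, with $\ell_t\subseteq\cG^{w_t}(p^ty)$, defined as long as $p^ty\notin\Sigma$. We call $w_t$ its \emph{weight} at time $t$.

We also use the functor $R(V)=V^{\otimes2}\otimes(V^\vee)^{\otimes2}$. The bundle $R(\cG)=\bigoplus_a\cR^a$ is graded, and the relation $\rightsquigarrow$ is defined for it in the same way.

\subsection{Degrees}

Cover $P\smallsetminus\Sigma$, over $\Z_K[1/N]$, by finitely many \emph{charts}. Each chart is the complement of a hypersurface section and comes with frames for the $\cG^a$. A subset of $P$, or of $P\times\PP^{r-1}$, has \emph{polynomial degree} if it is a Boolean combination of at most $c$ hypersurfaces of degree at most $p^c$. By B\'ezout's theorem, the degrees of the components of its closure have sum at most $p^c$.

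\begin{lem}\label{lem:deg}
In the frames at $y$ and $py$, the filtration $\Phi^{-1}\Fil^\bullet$ and the identification of its graded pieces with the $\cG^a(py)$ are given by rational functions of $y$ of degree at most $cp^2$.
\end{lem}

\begin{proof}
Let $r_a=\rk\Fil^a$. These data are encoded by the homomorphisms
\[ \det\Fil^a\to\textstyle\bigwedge^{r_a}\Fr^*\cG,\qquad [p]^*\cG^a\otimes\det\Fil^{a+1}\to\bigwedge^{r_{a+1}+1}\Fr^*\cG, \]
where $\det\Fil^a=\bigotimes_{b\geq a}[p]^*\det\cG^b$. They are regular outside a finite set, which has codimension at least $2$. The frames and their duals have poles of bounded order along the boundaries $D_1,D_2$ of the two charts. So the matrix entries have poles bounded by $c(pD_1+[p]^*D_2)$.
\end{proof}

By Cramer's rule, a condition on the weights of a trajectory during a bounded number of steps therefore defines a set of polynomial degree.

\subsection{From Galois representations to trajectories}

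Let $y\in P(\overline K)\smallsetminus\Sigma$ have order $m$ prime to $p$. Then $X_y$ extends to an \'etale cover over $W$. The representation $H^i_y\otimes\Q_p$ of the inertia group at $v$ is crystalline, and its filtered module contains the lattice
\[ \textstyle\bigoplus_{u\in(\Z/m\Z)^\times}M_u,\qquad M_u=H^i_{\mathrm{dR}}(X_W,L_{uy}). \]
Since $uy\notin\Sigma$, the $M_u$ and their Hodge graded pieces are free. The crystalline Frobenius $F$ maps $M_u$ to $M_{pu}$. It is divisible by $p^a$ on $\Fil^a$, and $p^{-a}F$ reduces modulo $p$ to the Deligne--Illusie map of $X_y$ on $\gr^a$ \cite{FM,DI}. By compatibility with \'etale pullback, this map is $\Phi$ on $\cG^a(uy)$. The same statements follow for $R(H^i_y\otimes\Q_p)$, formed over $\Q(\zeta_m)\otimes\Q_p$, with the lattices $R(M_u)$.

\begin{lem}\label{lem:galois}
Let $U$ be a subspace of $H^i_y\otimes\Q_p$ stable under inertia and $\Q(\zeta_m)$. Let $E$ be a commutative semisimple $\Q_p$-algebra of endomorphisms of $U$ that commutes with inertia and contains the image of $\Q(\zeta_m)$. Decompose $D_{\mathrm{cris}}(U)=\bigoplus_\tau D_\tau$ according to the field factors of $E\otimes W[1/p]$, so that
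\[ F(D_\tau)=D_{\sigma\tau},\qquad D_\tau\subseteq M_{u(\tau)}[1/p] \]
for a permutation $\sigma$ and units $u(\tau)$. Suppose that each $D_\tau$ has a single Hodge weight $w(\tau)$. Then there are subspaces $N_\tau\subseteq\cG^{w(\tau)}(u(\tau)y)$ with $\dim N_\tau=\dim D_\tau$ and $N_\tau\rightsquigarrow N_{\sigma\tau}$. The same holds after applying $R$.
\end{lem}

\begin{proof}
Let $\Lambda_\tau=D_\tau\cap M_{u(\tau)}$. Then $p^{-w(\tau)}F$ maps $\Lambda_\tau$ into $\Lambda_{\sigma\tau}$. The sum of the $D_\tau$ over a $\sigma$-orbit comes from a direct summand of $U$, so its Newton and Hodge numbers agree. Hence the colengths of these maps add up to zero over the orbit, and each map is bijective.

Suppose $x\in\Lambda_\tau$ is nonzero modulo $p$. Then so is $p^{-w(\tau)}Fx$. Its reduction is the image under $\Phi$ of the class of $x$ in $\cG^{w(\tau)}$, so that class is nonzero. We may thus take $N_\tau$ to be the image of $\Lambda_\tau$.
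\end{proof}

\section{Complex multiplication}\label{sec:CM}

In this section, we bound the order of a point with complex multiplication in terms of any large prime that does not divide it.

\subsection{The bound}

Call a torsion point $y\notin\Sigma$ \emph{special} if it has the property in part (a) or (b) of Main Theorem \ref{thm:CM}, as appropriate.

\begin{prop}\label{prop:CM}
If $y$ is special of order $m$ and $p\nmid m$, then $\varphi(m)\leq p^c\sqrt m$.
\end{prop}

The proof has four steps.
\begin{enumerate}[1.]
\item We show that $y$ gives many trajectories that often have the top weight $i$.
\item We show that a curve of trajectories cannot have top weight at a late time.
\item We confine the starting points to finitely many points and curves of $P$.
\item We count the multiples of $y$ on those curves.
\end{enumerate}

\subsection*{Step 1: Heavy trajectories}

Put $\delta=1/2$ in case (a) and $\delta=1/\rk\cG$ in case (b). A trajectory is \emph{$j$-heavy} if, for every $1\leq j'\leq j$, at least $\delta j'/2$ of the times $0\leq t<j'$ have $w_t=i$. In particular, $w_0=i$. It is \emph{heavy} if it is $j$-heavy for all $j$.

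\begin{lem}\label{lem:heavy}
For at least $\delta\varphi(m)/2$ units $u$, a heavy trajectory starts at $uy$.
\end{lem}

\begin{proof}
In case (a), let $U$ be the summand of $H^1_y\otimes\Q_p$ given by the largest CM subvariety of $A_y$. In case (b), let $U=H^i_y\otimes\Q_p$. In both cases $U$ is free over $\Q(\zeta_m)\otimes\Q_p$.

A crystalline representation of inertia with finite image is trivial. So the Zariski closure of inertia on $U$ is connected, and hence is a torus. This torus and $\Q(\zeta_m)$ lie in a commutative semisimple algebra $E$ over which $U$ is free of rank one. Each $D_\tau$ is then one-dimensional over a field that preserves the filtration, and Lemma \ref{lem:galois} applies. Every line in $N_\tau$ has weights $w(\sigma^t\tau)$.

Give $\tau$ a mass proportional to $\dim D_\tau$. This probability measure is $\sigma$-invariant, and $u(\tau)$ is uniformly distributed. The set where $w(\tau)=i$ has measure at least $\delta$. Apply the maximal ergodic inequality to the indicator function of its complement. The $\tau$ for which some initial average exceeds $1-\delta/2$ have measure at most $(1-\delta)/(1-\delta/2)\leq1-\delta/2$. The remaining $\tau$ give heavy trajectories.
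\end{proof}

\subsection*{Step 2: Trajectories along a curve}

We work with one chart at a time for the starting point. The frame identifies pairs $(z,\ell_0)$, where $\ell_0\subseteq\cG^i(z)$, with points of $P\times\PP^{r-1}$, where $r=\rk\cG^i$. Call an irreducible closed subvariety of $P$ \emph{wide} if it has dimension at least $2$, or if it is a translate of an elliptic curve by a point of order prime to $p$.

\begin{lem}\label{lem:curve}
Let $\Gamma$ be the normalization of an irreducible curve of degree at most $p^e$ in $P\times\PP^{r-1}$, and let $t\geq1$. Suppose that the projection $z\colon\Gamma\to P$ is nonconstant and meets the chart, and that $z(\Gamma)$ either misses $[p^t]^{-1}\Sigma$ or is wide. If the trajectory of a general point of $\Gamma$ has $w_t=i$, then $t\leq e+1$.
\end{lem}

\begin{proof}
For $0\leq s\leq t$, put $z_s=p^sz$. Let $d=\deg z^*\theta\geq1$, so that $\deg z_s^*\theta=p^{2s}d$. Pullbacks of complexes are derived. The general trajectory defines saturated line subbundles
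\[ \ell_s\subseteq\cH^i(z_s^*\cK^{w_s})/\text{torsion}. \]
The frame has bounded poles, so $\deg\ell_0\geq-cp^e$.

We first bound $\deg\ell_t$ from above. Embed $\Omega^i_X$ in a sum of copies of a sufficiently ample line bundle $\mathcal A$. The Picard bundle $\pi_*(\mathcal A\otimes\cP)$ has ample dual \cite[Theorem 6.3.48]{La}. It remains ample after a twist by $-\epsilon\theta$ for a small rational $\epsilon>0$, and this persists modulo all large $p$. Since $w_t=i$, the line bundle $\ell_t$ embeds in the pullback of a sum of copies of the Picard bundle. Therefore
\begin{equation}\label{eq:upper}
\deg\ell_t\leq-\epsilon p^{2t}d.
\end{equation}

Next we bound it from below. By \eqref{eq:DI2}, $\Fr^*\ell_{s-1}$ is a subbundle of $\cH^i(z_{s-1}^*\cD)/\text{torsion}$. It lies in the saturation of the subsheaf $\cH^i(z_{s-1}^*\cD^{w_s})/\text{torsion}$. Let $b_s$ be the colength of this subsheaf in its saturation. A subsheaf of $\Fr^*\ell_{s-1}$ of colength at most $b_s$ then maps nontrivially to $\ell_s$, so
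\begin{equation}\label{eq:lower}
\deg\ell_s\geq p\deg\ell_{s-1}-b_s.
\end{equation}
We claim that
\begin{equation}\label{eq:error}
b_s\leq\tfrac14\epsilon p^{2s}d.
\end{equation}

The number $b_s$ is at most the length of the torsion in $\cH^i(z_{s-1}^*(\cD/\cD^{w_s}))$. The Hodge spectral sequence degenerates at the generic point of $\Gamma$, so this length is at most the total length of the torsion in the sheaves $\cH^i(z_s^*\cK^a)$. Locally $\cK^a$ is a complex of free modules whose differentials have constant rank off $\Sigma$. The corresponding ideals of minors contain a fixed power of the ideal of $\Sigma$. Hence
\[ b_s\leq c\deg z_s^{-1}(\Sigma). \]
This proves \eqref{eq:error} if $z(\Gamma)$ misses $[p^t]^{-1}\Sigma$.

Otherwise $z(\Gamma)=B+x$, where $B$ is an elliptic curve and $x$ has order prime to $p$. Then
\[ \deg z_s^{-1}(\Sigma)\leq\#\Sigma\cdot p^{2s}d/(\theta\cdot B), \]
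and \eqref{eq:error} holds unless $\theta\cdot B$ is less than a constant $c_1$. If $P$ is simple in characteristic zero, there is no such $B$ for large $p$, because elliptic curves of degree less than $c_1$ are parametrized by a scheme of finite type with empty generic fiber.

It remains to treat the case where $X$ is a curve and $\theta\cdot B<c_1$. We may assume $x\in B$, since otherwise $z_s(\Gamma)$ misses $0$. The inclusion $B\subset J$ is pullback along a map $f\colon X\to B^\vee$ of degree $\theta\cdot B<p$. The trace of $f$ splits the filtered complex $z_{s-1}^*\cD$ into the part coming from $B^\vee$ and a complement. The first part has torsion cohomology. The complement has Hodge cohomology only in total degree $1$ at every point of $\Gamma$, since $f^*$ is injective on $B$. Its Hodge filtration is thus a filtration by subbundles, and $b_s=0$. This proves \eqref{eq:error}.

Iterating \eqref{eq:lower} now gives $\deg\ell_t\geq-cp^{e+t}-\tfrac12\epsilon p^{2t}d$. Together with \eqref{eq:upper}, this gives $\epsilon p^t\leq2cp^e$, and so $t\leq e+1$ for large $p$.
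\end{proof}

\subsection*{Step 3: Lowering the dimension}

\begin{lem}\label{lem:drop}
The starting points of heavy trajectories lie in a closed subset $Z\subset P$ of total degree at most $p^c$ with no wide component.
\end{lem}

\begin{proof}
Let $S_j\subseteq P\times\PP^{r-1}$ be the set of pairs in the chart whose trajectory is defined for $t<j$ and is $j$-heavy. These sets decrease with $j$. By Lemma \ref{lem:deg}, the closure $\overline S_j$ has total degree at most $p^{e_j}$, for an integer $e_j$ independent of $p$. Put $j^+=\max(j,2(e_j+3)/\delta)$. A $j^+$-heavy trajectory has $w_t=i$ for some $t$ with $e_j+2\leq t<j^+$.

We claim that no component $S$ of $\overline S_j$ with wide image in $P$ lies in $\overline S_{j^+}$. If it did, it would be a component of $\overline S_{j^+}$, so $S_{j^+}$ would contain a dense open subset of $S$. Cut $S$ with general hyperplanes from $P$ until its image is a curve, and then with general hyperplanes until it is itself a curve. We obtain an irreducible curve of degree at most $p^{e_j}$ that meets the open subset and is nonconstant in $P$. If the image of $S$ has dimension at least $2$, the image of this curve misses the finite set $[p^{j^+}]^{-1}\Sigma$. Otherwise its image is wide. Either case contradicts Lemma \ref{lem:curve}.

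A component of $\overline S_{j^+}$ with wide image lies in a component of $\overline S_j$ with wide image. So the largest dimension of such a component drops when we pass from $j$ to $j^+$. After at most $\dim P+r$ iterations none is left, and the final value of $j$ is independent of $p$. Take $Z$ to be the union over the charts of the images of $\overline S_j$.
\end{proof}

\subsection*{Step 4: Conclude}

\begin{proof}[Proof of Proposition \textup{\ref{prop:CM}}]
By Lemmas \ref{lem:heavy} and \ref{lem:drop}, the set $Z$ contains at least $\delta\varphi(m)/2$ points of $\langle y\rangle$. A component that meets $\langle y\rangle$ is either a point or a curve $Y$ that is not a translate of an elliptic curve.

Let such a curve $Y$ have degree $D$. It meets each distinct translate of itself in at most $D^2$ points. Its stabilizer in $P(k)$ is finite, and lies in $(Y-x_1)\cap(Y-x_2)$ for any $x_1,x_2\in Y$, so it has at most $D^2$ elements. Let $q=\#(Y\cap\langle y\rangle)$. Counting pairs by their difference gives $q^2\leq D^2m+D^2q$, and hence $q\leq2D^2\sqrt m$. Summing over the components of $Z$ gives the result.
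\end{proof}

\section{Galois images for curves}\label{sec:full}

In this section, $X$ is a curve of genus $g\geq2$. We show that the non-full points of order prime to $p$ lie on a divisor of degree at most $p^c$, first modulo $p$ and then in characteristic zero.

\subsection{Fourth moments}

Let $\bG=\GL_n$ if $X$ is not hyperelliptic, and $\bG=\GSp_n$ if it is. Let $\nu$ be the dimension of the $\bG$-invariants in $R$ of the standard representation. Thus $\nu=3$ if $X$ is hyperelliptic with $g\geq3$, and $\nu=2$ otherwise. The next lemma is a form of Larsen's alternative \cite{Ka}.

\begin{lem}\label{lem:larsen}
If $y$ is not full, then for every $\lambda$ the $\bG_\lambda$-invariants in $R$ have dimension greater than $\nu$.
\end{lem}

\begin{proof}
The group $\bG_\lambda$ is reductive \cite{Fa}. Suppose that the dimension is $\nu$ for one $\lambda$. Then each $\bG$-irreducible summand of $\mathfrak{gl}_n$ is $\bG_\lambda$-irreducible. In particular this holds for the derived Lie algebra of $\bG$. So $\bG_\lambda$ is not a torus and has the same derived group as $\bG$. Its determinant has infinite order, so $\bG_\lambda=\bG$.

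The representations form a compatible system \cite{Ri}, so the rank of $\bG_\lambda$ is independent of $\lambda$ \cite{Se}. So is the dimension of its commutant \cite{Fa}. A connected irreducible subgroup of maximal rank in $\GL_n$ or $\GSp_n$ is the whole group. Hence $y$ is full.
\end{proof}

\subsection{Picard bundles}

On $J\smallsetminus\{0\}$, write $\cE=\cG^1$ and $\cQ=\cG^0$. These bundles have rank $g-1$, and Grothendieck--Riemann--Roch gives $c_1(\cE)=-\theta$ and $c_1(\cQ)=\theta$. A superscript minus sign denotes pullback by $-1$. Serre duality gives $\cE^\vee\simeq\cQ^-$. Degree and stability are taken with respect to $\theta$.

If $X$ is not hyperelliptic, put $\cU=\Hom(\cE,\cQ)=\cQ^-\otimes\cQ$. If $X$ is hyperelliptic, then $\iota$ identifies $\cQ^-$ with $\cQ$ and gives $\cE\oplus\cQ$ an alternating form. We then put $\cU=\Sym^2\cQ\subseteq\Hom(\cE,\cQ)$, the bundle of maps with Lagrangian graph. In both cases the fiber of $\cU$ is the degree $-1$ part of the Lie algebra of $\bG$.

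\begin{lem}\label{lem:E}
The bundles $\cE$ and $\cQ$ are stable in every characteristic.
\end{lem}

\begin{proof}
It suffices to treat $\cE$. Let $\mathcal B$ be a general line bundle of degree $2g-3$, and map $X$ to $J\smallsetminus\{0\}$ by $x\mapsto\mathcal B(x)\otimes\Omega^{-1}$. This curve has class $\theta^{g-1}/(g-1)!$. Up to a twist, the restriction of $\cE$ has fibers $H^0(\mathcal B(x))$ and fits in an exact sequence
\begin{equation}\label{eq:restr}
0\to H^0(\mathcal B)\otimes\cO_X\to\cE|_X\to\mathcal B\otimes\Omega^{-1}\to0.
\end{equation}
The quotient has degree $-1$.

Let $\mathcal F\subsetneq\cE$ be a nonzero saturated subsheaf whose slope is at least that of $\cE$. In the normalization \eqref{eq:restr}, its restriction has degree greater than $-1$. So it maps to zero in the quotient. This means that for general $z\in J$ and general $x\in X$, every section in $\mathcal F(z)\subseteq H^0(\Omega\otimes L_z)$ vanishes at $x$. Hence $\mathcal F=0$, a contradiction.
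\end{proof}

\begin{lem}\label{lem:U}
The bundle $\cU$ is stable in characteristic zero and modulo all large $p$.
\end{lem}

\begin{proof}
Stability is an open condition \cite{Ma}, so we work over $\C$. For $g=2$, the bundle $\cU$ has rank one. Assume $g\geq3$. Tensor constructions on the polystable bundle $\cQ\oplus\cQ^-$ are polystable. Their direct summands correspond to the invariant subspaces for a reductive holonomy group $H$ acting on a fiber \cite{BK}.

Near the origin, $R\pi_*\cP$ is represented by a map $\cO\to\cO^g$ whose entries are local coordinates. So on the punctured formal neighborhood of the origin, $\cQ$ is the pullback of $T_{\PP^{g-1}}(-1)$. Each nonzero Schur functor of $T_{\PP^{g-1}}(-1)$ is an irreducible homogeneous bundle, hence simple. Its graded module of sections is therefore indecomposable, and remains so after completion. It follows that every nonzero Schur functor of $\cQ$ is indecomposable, and hence stable. This settles the hyperelliptic case.

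It also shows that $H$ acts irreducibly on $\mathfrak{sl}(\cQ)$ and on all symmetric powers of $\cQ$. The first fact makes the image of $H$ in $\PGL(\cQ)$ either finite or everything, and the second rules out a finite image. The same applies to $\cQ^-$. Suppose that $\cQ^-\otimes\cQ$ is not stable. By Goursat's lemma, $\cQ^-$ is a twist of $\cQ$ or $\cQ^\vee$ by a line bundle. So $\cE^-$ is a twist of $\cE$ or $\cE^\vee$.

Restrict to the curve used in \eqref{eq:restr}. Up to a twist, $\cE^-$ becomes
\[ \mathcal M=\ker\bigl(H^0(\Omega^2\otimes\mathcal B^{-1})\otimes\cO_X\to\Omega^2\otimes\mathcal B^{-1}\bigr), \]
where $\Omega^2$ is the square of the canonical bundle. It has degree $1-2g\equiv-1\pmod{g-1}$. If $\mathcal M$ is a twist of $\cE^\vee|_X$, then $g-1$ divides $2$. The rank is then $2$, and $\cE^\vee$ is itself a twist of $\cE$. So in every case $\mathcal M$ is a twist of \eqref{eq:restr} by a line bundle, necessarily of degree $-2$. This line bundle is a subbundle of $\mathcal M$, and hence of a trivial bundle. Its dual is globally generated of degree $2$, so $X$ is hyperelliptic.
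\end{proof}

\subsection{Invariant tensors modulo $p$}\label{sec:generic}

We now use \eqref{eq:DI} on $J'$. Outside the finite set $\ker\Ver$, it exhibits $\Fil^1=\Ver^*\cE$ as a subbundle of $\cE'\oplus\cQ'$. Since $\deg\Ver=p^g$ and $\Ver^*\theta=p\theta'$, every sheaf $\mathcal F$ on $J$ satisfies
\begin{equation}\label{eq:Vdeg}
\deg\mathcal F'=\deg\mathcal F,\qquad\deg\Ver^*\mathcal F=p\deg\mathcal F.
\end{equation}

The projection $\Fil^1\to\cE'$ is the Cartier operator. Its kernel at $z'$ is $H^0(X',(F_{X*}\cO_X/\cO_{X'})\otimes L_z')$. By Raynaud's theorem \cite[Th\'eor\`eme 4.1.1]{Ra1}, this vanishes for general $z$. We call $z$ \emph{ordinary} if it vanishes and $pz\neq0$. On the ordinary locus, $\Fil^1$ is the graph of a map
\[ \beta\colon\cE'\to\cQ', \]
and $1+\beta$ induces a graded isomorphism $h\colon\cG'\to\Ver^*\cG$.

\begin{lem}\label{lem:beta}
The map $\beta$ is a nonzero rational section of $\cU'$.
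\end{lem}

\begin{proof}
If $\beta=0$, then the subbundles $\Ver^*\cE$ and $\cE'$ coincide outside a finite set. This contradicts \eqref{eq:Vdeg}, since $\deg\cE\neq0$.

Suppose $X$ is hyperelliptic, and let $z$ be ordinary of order prime to $p$. The crystalline Frobenius multiplies the form $\langle x,\iota^*x'\rangle$ by $p$, and $\Fil^1$ is Lagrangian. So $\Phi$ respects the alternating forms, and the graph of $\beta(z')$ is Lagrangian. Such points $z$ are dense.
\end{proof}

\begin{prop}\label{prop:modp}
There is a hypersurface section of $J_k$ of degree at most $p^c$ that contains the reduction of every non-full point of order prime to $p$.
\end{prop}

\begin{proof}
Let $\beta$ act on $R(\cG')$ through the Lie algebra. On the ordinary locus,
\[ \Fil^0R(\cG')=\exp(\beta)\textstyle\bigoplus_{a\geq0}(\cR^a)'. \]
So an element $x\in(\cR^0)'$ lies in $\Fil^0$ if and only if $\beta x=0$. Its class in $\gr^0$ is then $h(x)$.

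Define saturated subsheaves $\cN_j\subseteq\cR^0$ by $\cN_0=\cR^0$ and, at the generic point,
\[ \cN_{j+1}'=\{x\in(\cR^0)':\beta x=0,\ h(x)\in\Ver^*\cN_j\}. \]
They decrease, and they are equal to a fixed sheaf $\cN$ from $j=\rho$ onwards, where $\rho=\rk\cR^0$. We claim that $\rk\cN\leq\nu$, and we may assume $\cN\neq0$.

The sheaf $\cN'$ lies in the subbundle $\Fil^0$ generically, and hence everywhere off $\ker\Ver$. Passing to $\gr^0$ gives an injection $\cN'\to\Ver^*\cN$ off $\ker\Ver$, between sheaves of the same rank. By \eqref{eq:Vdeg} we get $\deg\cN\leq p\deg\cN$, so $\deg\cN\geq0$.

On an abelian variety in any characteristic, tensor products of semistable sheaves are semistable modulo torsion \cite{MR,RR}. Let $\mu$ be the slope of $\cQ$. By Lemma \ref{lem:E}, each $\cR^a$ is semistable of slope $-2a\mu$. So $\cN$ is semistable of degree zero. Now consider the action map
\[ \cU\to\Hom(\cN,\cR^{-1}). \]
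The source is stable by Lemma \ref{lem:U}, the target is semistable, and both have slope $2\mu$. The map is therefore zero or injective. By Lemma \ref{lem:beta} it is not injective, so $\cU$ annihilates $\cN$.

In an irreducible representation of $\SL_n$ or $\Sp_n$ in characteristic zero, the vectors killed by the degree $-1$ part of the Lie algebra form the lowest graded piece. That piece has negative degree unless the representation is trivial. So the degree zero vectors in $R$ that are killed in this way form a space of dimension $\nu$. These linear conditions are defined over $\Z$, so the dimension is the same modulo large $p$. This proves the claim.

Suppose that $z,pz,\dots,p^{\rho-1}z$ are ordinary. The same recursion, applied to fibers, defines a subspace $N_\rho(z)\subseteq\cR^0(z)$, of dimension $\rk\cN$ for general $z$. By Lemma \ref{lem:deg}, it is cut out by equations that are linear in the $p^\rho$th powers of the coordinates, with coefficients of degree at most $p^c$ in $z$. So the set of $z$ for which one of these $\rho$ points is not ordinary, or $\dim N_\rho(z)>\nu$, has polynomial degree and is not dense. It lies in a hypersurface section of degree at most $p^c$.

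Finally, let $y$ be non-full of order prime to $p$. Let $U\subseteq R(H^1_y\otimes\Q_p)$ be the subspace of vectors fixed by an open subgroup of the Galois group. Its only Hodge weight is zero, so Lemma \ref{lem:galois} applies with $E=\Q(\zeta_m)\otimes\Q_p$. By Lemma \ref{lem:larsen}, we obtain subspaces $N(uy)\subseteq\cR^0(uy)$ of dimension greater than $\nu$, with $N(uy)\rightsquigarrow N(puy)$. If $y,\dots,p^{\rho-1}y$ are ordinary, then $N(y)\subseteq N_\rho(y)$. So $y$ reduces into the set just described.
\end{proof}

\subsection{Returning to characteristic zero}

An abelian subvariety of $J_k$ need not lift to $J$. We therefore move the divisor to characteristic zero before using it.

\begin{prop}\label{prop:lift}
There is a divisor in $|b^2\Theta|$ on $J_{\overline K}$, with $b\leq p^c$, that contains every non-full point of order prime to $p$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:modp}, there are an integer $e$ independent of $p$ and an integer $D\leq p^e$ with the following property: for every $v$ above $p$, a nonzero section $f_v\in H^0(J_k,\Theta^D)$ vanishes on the reductions of these points. Put $M=ge+1$, and choose $b$ with $2gMD\leq b^2\leq8gMD$. Let $\mathcal L=[b]^*\Theta\simeq\Theta^{b^2}$, which has $q=b^{2g}$ independent sections.

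Give $\Theta$ its canonical metric at every place, and give $\mathcal L$ the pullback metrics. Fix a nonzero section $s$ of $\Theta$. Elements of finite order in the theta group of $\mathcal L$ act by isometries, since translation preserves a canonical metric up to a constant. The theta group acts irreducibly on $H^0(\mathcal L)$ \cite{Mu}. So $H^0(\mathcal L)$ has a basis $s_1,\dots,s_q$ consisting of translates of $[b]^*s$ by such elements. At each place, the $s_j$ have the same supremum norm as $s$. In particular, they are integral above $p$.

Suppose that no nonzero section of $\mathcal L$ vanishes at all the points in question. Then we can choose $q$ of them with
\[ \Delta=\det(s_j(y_l))\neq0. \]
Fix $v$ above $p$ and lift $f_v$ to a section $\tilde f$ over $W$. The points $y_l$ are defined over $W$, so $\tilde f(y_l)$ is divisible by $p$. The submodule $\tilde f^MH^0(J_W,\Theta^{b^2-MD})$ is a direct summand of $H^0(J_W,\mathcal L)$, of rank $(b^2-MD)^g\geq q/2$. Computing in a basis adapted to this summand, we find $\|\Delta\|_v\leq p^{-Mq/2}$.

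At the other places we use the bounds on the $s_j$, with Hadamard's inequality at infinity. Torsion points have canonical height zero, so the product formula gives
\[ 0\leq cq+\tfrac12q\log q-\tfrac12Mq\log p. \]
Hence $M\log p\leq2c+g\log(8gM)+ge\log p$. This is false for large $p$.
\end{proof}

\section{Proof of the main theorems and applications}\label{sec:proof}

In this section, we choose the prime $p$, prove the two main theorems, and draw consequences for $L$-series and algebraic cycles.

\subsection{Proof of the main theorems}

By Chebyshev's estimate, for every $m\geq2$ there is a prime $p$, large enough for all the preceding arguments, with
\begin{equation}\label{eq:p}
p\nmid m,\qquad p\leq c\log m.
\end{equation}

\begin{proof}[Proof of Main Theorem \textup{\ref{thm:CM}}]
If $y$ is special of order $m$, then Proposition \ref{prop:CM} and \eqref{eq:p} give $\varphi(m)\leq(c\log m)^c\sqrt m$. So $m$ is bounded.
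\end{proof}

\begin{proof}[Proof of Main Theorem \textup{\ref{thm:full}}]
Part (b) follows from Proposition \ref{prop:lift} and the Manin--Mumford theorem \cite{Ra2}, which says that the torsion points on a divisor lie in finitely many torsion translates of proper abelian subvarieties.

For (c), let $y$ be non-full of order $m$, and choose $p$ as in \eqref{eq:p}. Fullness depends only on $\langle y\rangle$, so the divisor $Z$ of Proposition \ref{prop:lift} contains $uy$ for every unit $u$. For some $j\leq c(\log m)^2$, any $j$ consecutive integers include one that is prime to $m$ \cite{Iw}. So the divisor $\sum_{0\leq l<j}(Z-ly)$ contains all of $\langle y\rangle$. It lies in a hypersurface section of degree $D\leq(c\log m)^c$.

Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph} says that if a hypersurface section of degree $D$ contains a finite subgroup $T\subset J$, then there is a proper abelian subvariety $B$ with $\#((T+B)/B)\cdot\deg B\leq cD^g$. Taking $T=\langle y\rangle$ gives (c).

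For (a), suppose first that $J$ is simple. Then $B=0$ in (c), so $m\leq(c\log m)^c$ and $m$ is bounded. Suppose instead that $g=2$ and $y$ is not full. Then $n=2$, and by Lemma \ref{lem:larsen} every $\bG_\lambda$ is a torus. So $A_y$ has complex multiplication \cite{Fa}, and Main Theorem \ref{thm:CM}(a) applies.
\end{proof}

\subsection{Applications}\label{sec:app}

Our first application holds for every complex curve.

\begin{cor}
Let $X$ be a complex curve of genus at least $2$. As $Y$ ranges over the connected unramified abelian covers of $X$, the largest CM subvariety of the Jacobian of $Y$ has bounded dimension. In particular, only finitely many such $Y$ have a Jacobian with complex multiplication.
\end{cor}

\begin{proof}
Specialize $X$ to a smooth curve over $\overline\Q$. The covers specialize with it, and CM subvarieties specialize to CM subvarieties. So we may assume that $X$ is defined over a number field. The Jacobian of $Y$ is isogenous to the product of $J$ and one $A_y$ for each nontrivial cyclic quotient of the deck group. Now apply Main Theorem \ref{thm:CM}(a).
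\end{proof}

Next we return to $L$-series. For a full point, the factorization given by the symmetry cannot be refined.

\begin{cor}
Let $y$ be full of order $m$, and let $K_1$ be a number field over which $X_y$ and its deck group are defined. For a set of primes of $K_1$ of positive lower density, the characteristic polynomial of Frobenius on $H^1_y$, of degree $2g-2$, is irreducible over $\Q(\zeta_m)$.
\end{cor}

\begin{proof}
Choose $\lambda$ above a prime $\ell\equiv1\pmod m$. The Galois image contains an open subgroup of $\bG(\Q_\ell)$ \cite{Bo}. In such a subgroup, the elements whose characteristic polynomial is irreducible over $\Q_\ell$ form a nonempty open set. The result follows from the Chebotarev density theorem.
\end{proof}

Finally, we determine the algebraic cycles. We use Schoen's theorem \cite{Sc}, extended to abelian covers by Patel--Zhang \cite{PZ}, that the classes in $\bigwedge^n_{\Q(\zeta_m)}H^1_y\subseteq H^n(A_y,\Q)$ are algebraic.

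\begin{cor}
If $y$ is full, then every power of $A_y$ satisfies the Hodge conjecture, the Tate conjecture over number fields, and the Mumford--Tate conjecture. In particular, this holds for all but finitely many $y$ when $J$ is simple or $g=2$.
\end{cor}

\begin{proof}
Write $H^1_y\otimes\overline\Q_\ell=\bigoplus_uV_u$, and let $G$ be the connected $\ell$-adic monodromy group of $A_y$. By Schoen's theorem, the characters $\det V_u$ of $G$ are all equal. Each $V_u$ is irreducible, so the connected center of $G$ consists of the scalars. By fullness and Goursat's lemma, the derived group of $G$ is a product of copies of $\SL_n$ or of $\Sp_n$. Each $V_u$ is the standard representation of one factor, or its dual.

By classical invariant theory, the tensor invariants of the derived group are generated by those of degree $2$ and by determinants. Those of degree $2$ are spanned by divisor classes on $A_y\times A_y$ \cite{Fa}. The determinant tensor in $V_u^{\otimes n}$ is a K\"unneth component of the pullback of $\bigwedge^nV_u$ under the sum map $A_y^n\to A_y$, so it is algebraic. Determinants that mix isomorphic summands are obtained from these by applying endomorphisms. Thus every Tate class on a power of $A_y$ is algebraic.

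Hodge classes on abelian varieties are Tate classes \cite{De}, so they are algebraic too. The reductive group $G$ and the Mumford--Tate group now have the same tensor invariants, and hence they are equal.
\end{proof}

\end{document}
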